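\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\kk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Absolutely continuous spectrum for slowly decaying potentials with arbitrary stationary correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Schr\"odinger operator in $\R^d$, $d\ge2$, with potential
$(1+|X|_\infty)^{-\gamma}W_\omega(X)$, where $\gamma>\frac12$ and $W_\omega$ is any bounded stationary field. We prove that, almost surely, its a.c.\ spectrum fills the positive half-line with infinite multiplicity. No independence, mixing, oscillation or smoothness is assumed. The main tool is a deterministic bound on the change of momentum, which comes from subharmonicity.
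\end{abstract}

\section{Introduction and the main result}

This note concerns the absolutely continuous (a.c.) spectrum of Schr\"odinger operators whose potentials are rough and decay too slowly for the classical scattering theory. On the half-line, the basic fact is due to Deift and Killip \cite{dk}:

\smallskip
{\it A square integrable potential does not change the a.c.\ spectrum of $-d^2/dx^2$.}
\smallskip

This covers the decay $x^{-\gamma}$ with $\gamma>\frac12$, and random examples show that slower decay can destroy the a.c.\ spectrum \cite{kls}. Simon \cite{sim} conjectured that the condition $\int V^2(1+|X|)^{1-d}dX<\infty$ plays the same role in $\R^d$. Becker and Yang \cite{by} have recently disproved this. Still, $\gamma>\frac12$ is known to suffice when the decaying envelope multiplies independent centered random variables \cite{b1,b2,d04}. Those proofs rest on cancellations that come from independence. They leave open the case of a profile that is only statistically homogeneous, for example a strongly correlated field, or a quasi-periodic function with arbitrary frequencies. We solve this problem for envelopes that depend on the maximum norm $|X|_\infty$.

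\smallskip
Let $d\ge2$ and write $X=(x,y)\in\R\times\R^{d-1}$. Let $\{\vartheta_n\}_{n\in\Z^{d-1}}$ be a measure-preserving action on a probability space. All random potentials are real and jointly measurable. We call $Q_\omega$ {\it stationary in $y$} if $Q_{\vartheta_n\omega}(x,y)=Q_\omega(x,y+n)$, and we put
\[
q(x):=\E\int_{[0,1)^{d-1}}Q_\omega^2(x,y)\,dy .
\]
For a self-adjoint operator $H$, let $m_H(E)\in\{0,1,\dots,\infty\}$ be the multiplicity function of its a.c.\ part.

\begin{theorem}\label{main}
Suppose $|Q_\omega|,|V_\omega|\le K$, the potential $Q_\omega$ is stationary in $y$, and
\begin{equation}\label{decay}
\int_1^\infty x^{\sigma}q(x)\,dx<\infty\qquad\text{for some }\sigma>0 .
\end{equation}
Suppose $V_\omega=Q_\omega$ in a cone $\{x>x_0,\ |y|<cx\}$ with fixed $c>0$ and $x_0$. Then, almost surely, $H=-\Delta+V_\omega$ satisfies $m_H(E)=\infty$ for a.e.\ $E>0$.
\end{theorem}

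\begin{corollary}\label{cor}
Let $\gamma>\frac12$. Let $W_\omega$ be a bounded $\Z^d$-stationary field, $\{\omega_n\}_{n\in\Z^d}$ a bounded stationary real sequence, and $\varphi$ a bounded real function with compact support. If
\[
V_\omega(X)=(1+|X|_\infty)^{-\gamma}W_\omega(X)\qquad\text{or}\qquad
V_\omega(X)=\sum_{n\in\Z^d}(1+|n|_\infty)^{-\gamma}\omega_n\varphi(X-n),
\]
then, almost surely, $\sigma_{\rm ac}(-\Delta+V_\omega)=[0,\infty)$ and the multiplicity is infinite.
\end{corollary}

To deduce the corollary, define $Q_\omega$ by replacing $|X|_\infty$ with $|x|$, or $|n|_\infty$ with $|n_1|$. Then take $c=\frac12$, $x_0$ large and $0<\sigma<2\gamma-1$. There is no negative essential spectrum because $V_\omega$ decays.

\smallskip
\noindent{\bf Remark.} The power in \eqref{decay} is optimal: by Appendix 2, the theorem fails for every $\sigma<0$. We do not treat the endpoint $\sigma=0$. We also do not treat the Euclidean envelope $(1+|X|)^{-\gamma}$, since the proof needs level sets that are flat in some cone.
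\smallskip

The next lemma shows how the multiplicity will be detected from the time evolution.

\begin{lemma}\label{crit}
Let $H$ be self-adjoint. Suppose that vectors $w_1,\dots,w_l$ satisfy
\begin{equation}\label{bes0}
\Bigl\|\sum_{n}\int c_n(s)e^{-isH}w_n\,ds\Bigr\|^2\le C_1\sum_n\|c_n\|^2_{L^2}
\qquad\text{for all }c_n\in C_c^\infty(\R).
\end{equation}
Then, for every nonnegative $\varphi\in C_c(\R)$,
\[
\sum_n\langle\varphi(H)w_n,w_n\rangle\le C_1\int\varphi(E)\min\{m_H(E),l\}\,dE .
\]
\end{lemma}
\begin{proof}
Take $c_n=z_nc$ with $z\in\mathbb C^l$. By Plancherel's identity, the spectral measure of $\sum z_nw_n$ is a.c.\ and its density is at most $C_1|z|^2$. So the matrix spectral measure of $w_1,\dots,w_l$ has a density $D(E)$ with $0\le D(E)\le C_1$. In a spectral representation of $H$, the matrix $D(E)$ is the Gram matrix of $l$ vectors in a space of dimension $m_H(E)$. Hence its trace is at most $C_1\min\{m_H(E),l\}$.
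\end{proof}

\noindent{\bf Remark.} The key idea comes from Denisov's paper \cite{d21} on operator-valued potentials. There, the logarithm of the outgoing amplitude is subharmonic in the wave number. It is controlled at complex points by a dissipative identity, and the mean-value inequality carries that control to the real line, one dyadic layer at a time. The control holds only in a thin zone, which leads to the condition $\gamma>\frac23$.

We apply the same mechanism to a different amplitude and a different parameter. The amplitude is the determinant of the evolution compressed to the momenta $p_1>\lambda$. The parameter is a Galilean boost. A boost commutes with every potential, and the dissipative bound then holds in the whole upper half-plane. This is how we reach $\gamma>\frac12$.

\smallskip
\noindent{\bf Some previous results.} The survey \cite{d12} describes the work on Simon's conjecture up to 2012. For deterministic long-range potentials, the a.c.\ spectrum has been obtained under oscillation conditions \cite{lns,d04} and under conditions on the angular derivatives \cite{per}. For independent random variables with a decaying envelope, see \cite{rs,b1,b2,d04}. The preprint \cite{oai} treats weak independent disorder without decay on $\Z^d$, $d\ge3$. Theorem \ref{main} uses none of these hypotheses. To the best of our knowledge, the conclusion of Corollary \ref{cor} was not known for general stationary profiles for any $\gamma<1$.

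\smallskip
\noindent{\bf Motivation.} Lemma \ref{golden} below holds for every bounded square integrable potential. Informally, it says that a potential of size $T^{-\gamma}$ deflects at most a fraction $T^{1-2\gamma}$ of the states in a region of diameter $T$. The waves emitted from the origin form a far smaller fraction, so a specially designed potential could deflect them all. Under stationarity this is unlikely. The translates of one wave in $y$ and in time occupy a fixed portion of the phase space, and they all have the same chance of being deflected.

\smallskip
\noindent{\bf Structure of the paper.} Section 2 contains the estimates on the change of momentum. Theorem \ref{main} is proved in Section 3. The inequality derived from subharmonicity is in Appendix 1, and the example for $\sigma<0$ is in Appendix 2.

\bigskip
\noindent{\bf Notation}
\medskip

$\bullet$ $p=(p_1,p_\perp)=-i\nabla$ and $\langle a\rangle=(1+|a|^2)^{1/2}$. For a projection $P$, we write $P^\perp=1-P$.

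$\bullet$ $\|\cdot\|_{S_1}$ and $\|\cdot\|_{S_2}$ are the trace norm and the Hilbert--Schmidt norm. The latter is lower semicontinuous under strong convergence, and $\|V\varphi(p)\|_{S_2}=(2\pi)^{-d/2}\|V\|_{L^2}\|\varphi\|_{L^2}$.

$\bullet$ $\mathcal G$ is the linear span of the products $g_1(p_1)\cdots g_d(p_d)$ with $g_i\in C_c^\infty(\R)$.

$\bullet$ A bounded random operator $A$ is {\it covariant} if $A_{\vartheta_n\omega}=\mathcal T_nA_\omega\mathcal T_n^*$, where $\mathcal T_nf(x,y)=f(x,y+n)$. With $\mathcal C=\R\times[0,1)^{d-1}$, we put $\|A\|_\tau^2:=\E\|A\one_{\mathcal C}\|_{S_2}^2$. Splitting $\R^d$ into the translates of $\mathcal C$ shows that $\|A^*\|_\tau=\|A\|_\tau$.

$\bullet$ The value of the constant $C$ can change from line to line.

\section{Two estimates on the change of momentum}

In the first two lemmas, $V\in L^2(\R^d)$ is a nonrandom real function with $|V|\le K$. We begin with a truncated operator. Let $P$ be the projection onto the momenta $|p_\perp|\le M$, and let $H_M=p^2+PVP$.

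\begin{lemma}\label{trunc}
If $g_1\in C_c^\infty(\R)$, then
\[
\|[g_1(p_1),e^{-itH_M}]\|_{S_2}^2\le C_{d,g_1}M^{d-1}|t|\,\|V\|_{L^2}^2 .
\]
\end{lemma}
\begin{proof}
Let $P_{R,s}$ be the projection onto the momenta in the set $\{|p_1-s|\le R,\ |p_\perp|\le M\}$. Put $H_{R,s}=p^2+P_{R,s}VP_{R,s}$. Multiplication by $e^{isx}$ commutes with $V$ and shifts $p_1$, so
\[
e^{-isx}H_{R,s}e^{isx}=H_{R,0}+2sp_1+s^2 .
\]
Consequently,
\[
N_R(s):=\|[g_1(p_1),e^{-itH_{R,s}}]\|_{S_2}^2=\|[g_1(p_1+s),e^{-it(H_{R,0}+2sp_1)}]\|_{S_2}^2 .
\]
The last commutator vanishes on the kernel of $P_{R,0}$. On the range of $P_{R,0}$, we discretize. Divide the momentum set into small cells, replace $p^2$ and $p_1$ by their cell averages, and compress $W=P_{R,0}VP_{R,0}$ to the step functions. The new commutator vanishes on the orthogonal complement of the step functions.

On the step functions, apply Lemma \ref{matrix} with $\xi=2s$, together with the bound
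\[
|g_1(a+s)-g_1(b+s)|^2\le C|a-b| .
\]
As the mesh tends to zero, the three discretized operators converge in norm, because $W$ is compact. Lower semicontinuity and Fatou's lemma give
\[
\int_\R N_R(s)\,ds\le C|t|\,\|W\|_{S_2}^2\le C|t|\,RM^{d-1}\|V\|_{L^2}^2 .
\]
So there is $s_R$ with $|s_R|\le R/2$ and $N_R(s_R)\le C|t|M^{d-1}\|V\|_{L^2}^2$. As $R\to\infty$, we have $P_{R,s_R}\to P$ strongly. Hence $e^{-itH_{R,s_R}}\to e^{-itH_M}$ strongly, and the lemma follows.
\end{proof}

Next we remove the truncation. We use the following standard fact. Let $A$ and $B$ be self-adjoint, with $B$ bounded and $B\le\Lambda<\Lambda'\le A$. If $Y$ is bounded and maps into the domain of $A$, then
\begin{equation}\label{syl}
Y=\int_0^\infty e^{-sA}(AY-YB)e^{sB}ds,\qquad
\|Y\|_{S_2}\le\frac{\|AY-YB\|_{S_2}}{\Lambda'-\Lambda}.
\end{equation}

\begin{lemma}\label{golden}
Let $H=p^2+V$ and $g\in\mathcal G$. Then
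\[
\|\langle p\rangle^2[g(p),e^{-itH}]\|_{S_2}^2\le C_{d,K,g}(1+|t|)\|V\|_{L^2}^2 .
\]
\end{lemma}
\begin{proof}
Write $\epsilon=\|V\|_{L^2}$ and $U=e^{-itH}$. We first omit the factor $\langle p\rangle^2$ and assume that $g$ is a single product. Choose $\Lambda\ge2$ so that $g$ is supported in $\{p^2\le\Lambda-1\}$. Take $M^2=\Lambda+K+2$ and define the projections
\[
P_0=\one_{p^2\le\Lambda-1},\qquad P_1=\one_{p^2\le\Lambda+K+1},\qquad
\chi=\one_{H\le\Lambda},\qquad \Pi=\one_{H_M\le\Lambda+1}.
\]
We have
\[
H\,\chi^\perp P_0-\chi^\perp P_0\,p^2=\chi^\perp VP_0,\qquad
(P_1^\perp HP_1^\perp)\,P_1^\perp\chi-P_1^\perp\chi\,H=-P_1^\perp VP_1\chi .
\]
By \eqref{syl}, $\|\chi^\perp P_0\|_{S_2}+\|P_1^\perp\chi\|_{S_2}\le C\epsilon$. It follows that $\|V\chi\|_{S_2}\le C\epsilon$ and $\|P^\perp\chi\|_{S_2}\le C\epsilon$. Thus
\[
D:=(H-H_M)\chi=P^\perp V\chi+PVP^\perp\chi\qquad\text{satisfies}\qquad\|D\|_{S_2}\le C\epsilon .
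\]
Since $H_M\Pi^\perp\chi-\Pi^\perp\chi H=-\Pi^\perp D$, another use of \eqref{syl} gives $\|\Pi^\perp\chi\|_{S_2}\le C\epsilon$.

On the range of $P^\perp$ we have $H_M\ge M^2$, so $\Pi=\Pi P$. Therefore $\Pi D=(\Pi V)(P^\perp\chi)$. Also,
\[
\|\Pi V\|_{S_2}\le\|\Pi\langle p\rangle^2\|\,\|\langle p\rangle^{-2}PV\|_{S_2}\le C\epsilon .
\]
Hence $\|\Pi D\|_{S_1}\le C\epsilon^2$. The operator $\Phi=\Pi\chi$ satisfies $H_M\Phi-\Phi H=-\Pi D$. By Duhamel's formula, $e^{-itH_M}\Phi-\Phi U$ has trace norm at most $C|t|\epsilon^2$. Its operator norm is at most $2$, so its $S_2$ norm is at most $C|t|^{1/2}\epsilon$. Using the bounds on $\Pi^\perp\chi$ and $\chi^\perp P_0$, we obtain
\[
\|(e^{-itH_M}-U)P_0\|_{S_2}\le C(1+|t|)^{1/2}\epsilon .
\]

The projection $P_0$ commutes with all functions of $p$. So the last estimate and Lemma \ref{trunc} give
\[
\|[g_1(p_1),U]P_0\|_{S_2}\le C(1+|t|)^{1/2}\epsilon .
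\]
The same holds for every coordinate. By the Leibniz rule, it holds for $[g,U]P_0$. It also holds for $[g,U]P_0^\perp=P_0[g,U]P_0^\perp$, by taking the adjoint and replacing $t$ with $-t$. By linearity, $[g,U]$ obeys this bound for all $g\in\mathcal G$.

Finally, $\tilde g=\langle p\rangle^2g$ belongs to $\mathcal G$, and
\[
\langle p\rangle^2[U,g]=[U,\tilde g]+UVg-VgU-V[U,g].
\]
Every term on the right has the required bound.
\end{proof}

The second estimate is the version of Lemma \ref{golden} per unit transversal area.

\begin{lemma}\label{area}
Let $Q$ be stationary in $y$, with $|Q|\le K$ and $q\in L^1(\R)$. If $g\in\mathcal G$, then
\[
\|\langle p\rangle^2[g(p),e^{-it(p^2+Q)}]\|_\tau^2\le C_{d,K,g}(1+|t|)\int_\R q(x)\,dx .
\]
\end{lemma}
\begin{proof}
Put $\mathcal A(V)=\langle p\rangle^2[g(p),e^{-it(p^2+V)}]$ and $B_L=[0,L)^{d-1}$, where $L\in\mathbb N$. By stationarity and Lemma~\ref{golden},
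\[
\sum_{n\in B_L\cap\Z^{d-1}}\E\|\mathcal A(Q\one_{y\in B_L-n})\one_{\mathcal C}\|_{S_2}^2
\le\E\|\mathcal A(Q\one_{y\in B_L})\|_{S_2}^2\le C(1+|t|)L^{d-1}\int q .
\]
A fixed proportion of the points $n$ lie at distance at least $L/4$ from $\partial B_L$. For one of them, call it $n_L$, the corresponding term is at most $C(1+|t|)\int q$. The boxes $B_L-n_L$ exhaust $\R^{d-1}$, so the evolutions converge strongly as $L\to\infty$. Lower semicontinuity and Fatou's lemma finish the proof.
\end{proof}

\section{Iteration over dyadic times and the proof of the main theorem}

We can assume that $\sigma<1$ and $c\le1$. Replace $x$ by $x+b$ in both potentials, where $b\ge\max\{x_0,1\}$. This changes $H$ by a unitary equivalence, and it gives
\begin{equation}\label{stand}
V=Q\ \text{ in }\{x>0,\ |y|<cx\},\qquad\int_T^\infty q\,dx\le C_0T^{-\sigma}\quad\text{for }T>0,
\end{equation}
with $C_0$ independent of $b$. All constants in this section are independent of $b$ and $\omega$.

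Fix $k>0$, and put $\kk=(k,0)\in\R^d$ and $r=ck/100$. We make the following choices.

\smallskip
$\bullet$ A real vector field $\alpha\in C_c^\infty(\R^d)$ with $|\alpha|\le2r$ and $\alpha(p)=p-\kk$ for $|p-\kk|\le r$. We put $\beta(p)=p-\kk-\alpha(p)$.

$\bullet$ A function $g\in\mathcal G$ supported in $\{|p-\kk|\le r\}$, with $0\le g\le1$ and $g=1$ near $\kk$. Thus $\beta g=0$.

$\bullet$ A function $f$ with $\hat f\in C_c^\infty$, $\hat f(\kk)\ne0$ and $g(p)f=f$. We put $f_n(x,y)=f(x,y-n)$ for $n\in\Z^{d-1}$.
\smallskip

We will compare $e^{-itH}$ with an auxiliary evolution, in which the momenta far from $\kk$ are absorbed. Let
\[
a(x)=\langle x\rangle^{-1+\sigma/2},\qquad\Gamma=\beta(p)\cdot a(x)\beta(p),\qquad
\mathcal L=-i(p^2+Q)-\Gamma .
\]
The operator $\mathcal L$ is dissipative on the Sobolev space $H^2$. For $\lambda>K$, the form of $e^{-i\pi/4}(\lambda-\mathcal L)$ is coercive on $H^1$. By the Lax--Milgram lemma and elliptic regularity, $\lambda-\mathcal L$ maps $H^2$ onto $L^2$. So $\mathcal L$ generates a covariant contraction semigroup $S(t)$, and
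\begin{equation}\label{diss}
\|S(t)h\|^2+2\int_0^t\|a^{1/2}\beta S(s)h\|^2ds=\|h\|^2 .
\end{equation}

The first lemma shows that the absorption keeps the solution near the ray $X=2\kk t$. Its proof is a weighted estimate in the spirit of Combes and Thomas \cite{ct}.

\begin{lemma}\label{conf}
Let $\rho(X)=|X|$ or $\rho(X)=|x|$. Let $T$ be large and put $\mathcal O_t=\{X:\rho(X-2\kk t)\ge6rT\}$. Then $u(t)=S(t)h$ satisfies
\[
\sup_{0\le t\le T}\|\one_{\mathcal O_t}u(t)\|^2+\int_0^T\|\one_{\mathcal O_t}a^{1/2}\beta u(t)\|^2dt
\le CT^{-6}\|\langle\rho\rangle^{20}h\|^2 .
\]
\end{lemma}
\begin{proof}
By density, we can take $h\in H^2$. Put
\[
\kappa=\frac{3\log T}{rT},\qquad\phi(t,X)=\kappa\min\{\rho(X-2\kk t),6rT\}-5r\kappa t,\qquad\psi=e^\phi u .
\]
Then $|\nabla\phi|\le\kappa$ and $\partial_t\phi+2\kk\cdot\nabla\phi=-5r\kappa$.

We claim that $e^{\pm\phi}\beta e^{\mp\phi}=\beta+B_\pm$ with $\|B_\pm\|\le C\kappa$. For the term $p$ this is clear. The operator $\alpha(p)$ is a convolution with a Schwartz function. The quantity $|e^{\phi(t,X)-\phi(t,X')}-1|$ is at most $2\kappa|X-X'|$ if $|X-X'|\le1/\kappa$, and it never exceeds $T^{18}$. Young's inequality gives the claim.

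The equation for $u$ yields
\[
\frac12\frac d{dt}\|\psi\|^2=\langle\partial_t\phi\,\psi,\psi\rangle+2\re\langle p\psi,\psi\nabla\phi\rangle
-\re\langle a(\beta+B_+)\psi,(\beta+B_-)\psi\rangle .
\]
Insert $p=\kk+\alpha+\beta$ in the second term. The part with $\kk$ and the first term add up to $-5r\kappa\|\psi\|^2$. The part with $\alpha$ is at most $4r\kappa\|\psi\|^2$. On the support of $\nabla\phi$ we have $|x|\le CT$, so the part with $\beta$ is at most
\[
\tfrac14\|a^{1/2}\beta\psi\|^2+C\kappa^2T^{1-\sigma/2}\|\psi\|^2 .
\]
The third term is at most $-\frac34\|a^{1/2}\beta\psi\|^2+C\kappa^2\|\psi\|^2$. Since $\kappa T^{1-\sigma/2}\to0$, for large $T$ we get
\[
\frac d{dt}\|\psi\|^2+\|a^{1/2}\beta\psi\|^2+r\kappa\|\psi\|^2\le0 .
\]
Integrate this and use $e^\phi\beta u=(\beta+B_+)\psi$. The result is
\[
\sup_{0\le t\le T}\|e^\phi u\|^2+\int_0^T\|e^\phi a^{1/2}\beta u\|^2dt\le C\|e^{\phi(0,\cdot)}h\|^2 .
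\]
On $\mathcal O_t$ we have $e^\phi\ge e^{r\kappa T}=T^3$. At time zero, $e^\phi\le e$ where $\rho\le1/\kappa$, and $e^\phi\le T^{18}\le C\rho^{20}$ elsewhere. The lemma follows.
\end{proof}

Put $u_n(t)=S(t)f_n$. The next lemma says that these functions, with their time translates, form a Bessel family. So a Hilbert--Schmidt bound controls each of them on average.

\begin{lemma}\label{bessel}
There is a constant $C_1$ such that, for every finite family of compactly supported $c_n\in L^2(0,\infty)$,
\begin{equation}\label{b1}
\Bigl\|\sum_n\int_0^\infty c_n(t)u_n(t)\,dt\Bigr\|^2\le C_1\sum_n\|c_n\|_{L^2}^2 .
\end{equation}
Moreover, for every covariant $A$ and every $n$,
\begin{equation}\label{b2}
\int_0^\infty\E\|Au_n(t)\|^2dt\le C_1\|A\|_\tau^2 .
\end{equation}
\end{lemma}
\begin{proof}
Define $F:\ell^2(\Z^{d-1})\to L^2(\R^d)$ by $Fz=\sum z_nf_n$. The operator $\langle x\rangle^{20}F$ is bounded. Apply Lemma \ref{conf} with $\rho=|x|$ and $T=t$. The complement of $\mathcal O_t$ lies in $\{x\ge kt\}$, so
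\[
\|F^*S(t)F\|\le C\langle t\rangle^{-3}.
\]
By the Sz.-Nagy dilation theorem \cite{sf}, there is a unitary group on a larger Hilbert space whose compression is $S(t)$ for $t\ge0$. Replacing $S$ by this group can only increase the left side of \eqref{b1}. With $c(t)=\{c_n(t)\}$, the left side is therefore at most
\[
\iint\|F^*S(|t-t'|)F\|\,\|c(t)\|_{\ell^2}\|c(t')\|_{\ell^2}\,dt\,dt' ,
\]
and \eqref{b1} follows from Young's inequality.

By duality, $\sum_j\int_0^\infty|\langle u_j(t),h\rangle|^2dt\le C_1\|h\|^2$ for all $h$. Now split $\R^d$ into the translates of $\mathcal C$ and use stationarity:
\[
\int_0^\infty\E\|Au_n(t)\|^2dt=\E\sum_j\int_0^\infty\|\one_{\mathcal C}Au_j(t)\|^2dt
\le C_1\E\|\one_{\mathcal C}A\|_{S_2}^2=C_1\|A\|_\tau^2 .\qedhere
\]
\end{proof}

We can now make one step of the iteration. Define
\[
v_n(t)=g(p)u_n(t),\qquad w_n(t)=e^{itH}v_n(t).
\]

\begin{lemma}\label{step}
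For each $n$, all large $T$ and all $s\in[0,3T]$,
\[
\frac1T\int_T^{2T}\E\|w_n(t+s)-w_n(t)\|\,dt\le C_nT^{-\sigma/8}.
\]
\end{lemma}
\begin{proof}
We drop the index $n$. For $t\in[T,5T]$, let $B_t(R)$ be the ball with center $2\kk t$ and radius $RrT$. By the choice of $r$,
\begin{equation}\label{ball}
B_t(90)\subset\{x>kT,\ |y|<cx\}.
\end{equation}
Apply Lemma \ref{conf} with $\rho=|X|$ and with $5T$ in place of $T$. For $t\in[T,5T]$, it gives
\begin{equation}\label{out}
\|\one_{B_t(30)^c}u(t)\|\le CT^{-3},\qquad\int_T^{5T}\|\one_{x\le kT}\,a^{1/2}\beta u\|^2dt\le CT^{-6}.
\end{equation}
Since $g(p)$ has a Schwartz kernel, we also have
\begin{equation}\label{outv}
\|\one_{B_t(40)^c}v(t)\|\le CT^{-3}.
\end{equation}

\smallskip
{\it Comparison with a stationary unitary evolution.} Let $H_T=p^2+Q\one_{x>kT}$ and $U(s)=e^{-isH_T}$. By Lemma \ref{area} and \eqref{stand},
\begin{equation}\label{hs}
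\|\langle p\rangle^2[g,U(s)]\|_\tau^2\le CT^{1-\sigma},\qquad|s|\le3T .
\end{equation}
For $t\in[T,2T]$ and $s\in[0,3T]$, Duhamel's formula reads
\[
v(t+s)=gU(s)u(t)-\int_0^sgU(s-s')\bigl(iQ\one_{x\le kT}+\beta\cdot a\beta\bigr)u(t+s')\,ds' .
\]
The operators $gU(s)\beta$ are uniformly bounded. So, by \eqref{out}, the terms containing $Q\one_{x\le kT}$ and $a\one_{x\le kT}$ have norm $O(T^{-2})$. Hence
\[
v(t+s)-U(s)v(t)=\bigl([g,U(s)]-A_s\bigr)u(t)+O(T^{-2}),
\]
where
\[
A_s:=\int_0^sgU(s-s')\,\beta\cdot a\one_{x>kT}\,\beta S(s')\,ds' .
\]
The operator $A_s$ is covariant. By \eqref{diss} and duality,
\[
\|A_s^*h\|^2\le\int_0^s\|a^{1/2}\one_{x>kT}\,\beta U(s'-s)gh\|^2ds' .
\]
Since $\beta g=0$, we have $\beta Ug=\beta[U,g]$. Sum over an orthonormal basis of $L^2(\mathcal C)$, take the expectation, and use \eqref{hs}. This gives
\[
\|A_s\|_\tau^2\le C\,T\cdot T^{-1+\sigma/2}\cdot T^{1-\sigma}=CT^{1-\sigma/2}.
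\]
Put $\delta(t,s)=\|v(t+s)-U(s)v(t)\|+T^{-3}$. By \eqref{b2},
\begin{equation}\label{delta}
\frac1T\int_T^{2T}\E\,\delta(t,s)^2dt\le CT^{-\sigma/2},\qquad0\le s\le3T .
\end{equation}

\smallskip
{\it Comparison with $H$.} Fix $t\in[T,2T]$ and put $z(s)=U(s)v(t)$. These functions are uniformly bounded in $H^2$, because $v(t)$ has bounded momentum and $Q$ is bounded.

Take smooth cutoffs $\theta_s$ and $\tilde\theta_s$ with values in $[0,1]$, obtained by translating and rescaling two fixed functions. We require that $\theta_s=1$ on $B_{t+s}(60)$ and $\theta_s=0$ outside $B_{t+s}(90)$. We require that $\tilde\theta_s=0$ on $B_{t+s}(40)$ and $\tilde\theta_s=1$ outside $B_{t+s}(50)$. By \eqref{outv} and interpolation between $L^2$ and $H^2$,
\[
\|(1-\theta_s)z(s)\|\le\|\tilde\theta_sz(s)\|\le C\delta(t,s),\qquad
\|\tilde\theta_sz(s)\|_{H^1}\le C\delta(t,s)^{1/2}.
\]
By \eqref{ball} and \eqref{stand}, the potentials of $H$ and $H_T$ agree on the support of $\theta_s$. Therefore
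\[
\Bigl\|\frac d{ds}e^{isH}\theta_sz(s)\Bigr\|=\|(\partial_s\theta_s+i[p^2,\theta_s])z(s)\|
\le\frac CT\|\tilde\theta_sz(s)\|_{H^1}\le\frac CT\,\delta(t,s)^{1/2}.
\]
Integrating in $s$, we get
\[
\|w(t+s)-w(t)\|=\|e^{isH}v(t+s)-v(t)\|\le C\delta(t,s)+\frac CT\int_0^{3T}\delta(t,s')^{1/2}ds' .
\]
It remains to average in $t$ and $\omega$, and to apply \eqref{delta} with H\"older's inequality.
\end{proof}

{\it Proof of Theorem \ref{main}.} Fix $l$ distinct points $n\in\Z^{d-1}$. All sums over $n$ below run over these points. Define
\[
w_{n,j}=2^{-j}\int_{2^j}^{2^{j+1}}w_n(t)\,dt .
\]
By Lemma \ref{step}, $\E\|w_{n,j+1}-w_{n,j}\|\le C_n2^{-j\sigma/8}$ for large $j$. So the limit $w_n^\infty=\lim_jw_{n,j}$ exists almost surely, $\|w_n^\infty\|\le\|f\|$, and
\begin{equation}\label{tail}
\E\|w_n^\infty-w_{n,j}\|\le C_n2^{-j\sigma/8}.
\end{equation}
Let $c_n\in C_c^\infty(\R)$. Shifting the interval of integration by $s$ changes $w_{n,j}$ by $O(|s|2^{-j})$. Hence
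\[
\sum_n\int c_n(s)e^{-isH}w_n^\infty\,ds
=\lim_{j\to\infty}2^{-j}\int_{2^j}^{2^{j+1}}e^{itH}g(p)\Bigl(\sum_n\int c_n(s)u_n(t+s)\,ds\Bigr)dt .
\]
By \eqref{b1}, the vectors $w_n^\infty$ satisfy \eqref{bes0}, with $C_1$ independent of $l$ and $b$. For nonnegative $\varphi\in C_c^\infty(\R)$, Lemma \ref{crit} gives
\begin{equation}\label{last}
\sum_n\langle\varphi(H)w_n^\infty,w_n^\infty\rangle\le C_1\int\varphi(E)\min\{m_H(E),l\}\,dE .
\end{equation}
The right side does not depend on the translation $b$.

We now let $b\to\infty$. Every bounded set eventually lies in the translated cone. So \eqref{decay} implies that $\E\|Vh\|+\E\|Qh\|\to0$ for bounded $h$ with compact support, and hence for all $h\in L^2$. The free solution $u_n^{(0)}(t)=e^{-itp^2}f_n$ satisfies $\Gamma u_n^{(0)}=0$ and $gu_n^{(0)}=u_n^{(0)}$. By Duhamel's formula,
\[
\E\|u_n(t)-u_n^{(0)}(t)\|\to0\quad(t\ge0),\qquad
\E\|e^{-itH}f_n-u_n^{(0)}(t)\|\to0\quad(t\in\R).
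\]
Thus $\E\|w_{n,j}-f_n\|\to0$ for each $j$. Since \eqref{tail} is uniform in $b$, it follows that $\E\|w_n^\infty-f_n\|\to0$.

Let $\nu$ be the density of the spectral measure of $f$ for the operator $p^2$. The functions $f_n$ have the same density. Write $\varphi(H)$ as a Fourier integral of $e^{-itH}$. The convergence just proved shows that the left side of \eqref{last} tends to $l\int\varphi\nu\,dE$ in probability. Therefore, almost surely,
\[
l\int\varphi\nu\,dE\le C_1\int\varphi\min\{m_H,l\}\,dE .
\]
Use this for all $l$ and for a countable dense family of nonnegative functions $\varphi$. Almost surely, $C_1m_H\ge l\nu$ a.e.\ for every $l$. So $m_H=\infty$ a.e.\ on $\{\nu>0\}$. This set contains a neighborhood of $k^2$, because $\hat f(\kk)\ne0$. Countably many such neighborhoods cover $(0,\infty)$, and the theorem is proved. \qed

\section{Appendix 1: an inequality obtained from subharmonicity}

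The next lemma is where the mean-value inequality enters. It is a relative of the trace formula used in \cite{dk}. A closely related argument, for the minors of an evolution that depends linearly on a parameter, appears in \cite{d11}.

\begin{lemma}\label{matrix}
Let $A,J,W$ be Hermitian matrices. Suppose $A$ and $J$ are diagonal, and let $J_a$ be the diagonal entries of $J$. Put $U_\xi=e^{-it(A+W+\xi J)}$. Then
\[
\int_\R\sum_{a,b}|J_a-J_b|\,|U_\xi(a,b)|^2\,d\xi\le2\pi|t|\,\|W\|_{S_2}^2 .
\]
\end{lemma}
\begin{proof}
We can assume $t>0$. Let $\lambda\in(\min J_a,\max J_a)$ be different from all $J_a$. Let $\Pi=\one_{J>\lambda}$ and let $m$ be its rank. Denote by $\mathbf H$ and $\mathbf J$ the additive actions of $A+W$ and $J$ on the $m$-th exterior power. Let $\Omega$ be the wedge product of the basis vectors with $J_a>\lambda$.

The matrix $\mathbf N=\operatorname{tr}(J\Pi)-\mathbf J$ is nonnegative, and its kernel is spanned by $\Omega$. Consider the entire function
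\[
D(\zeta)=\langle e^{-it(\mathbf H-\zeta\mathbf N)}\Omega,\Omega\rangle .
\]
We need three facts about it.

First, $\psi(s)=e^{-is(\mathbf H-\zeta\mathbf N)}\Omega$ satisfies
\[
\frac d{ds}\|\psi\|^2=-2(\im\zeta)\langle\mathbf N\psi,\psi\rangle .
\]
So $|D|\le1$ in the closed upper half-plane.

Second, for real $\xi$, the value $|D(\xi)|$ is the modulus of the determinant of the block $\Pi U_\xi\Pi$. With $B_\xi=\Pi^\perp U_\xi\Pi$, unitarity gives
\[
|D(\xi)|^2=\det(1-B_\xi^*B_\xi)\le\exp(-\|B_\xi\|_{S_2}^2).
\]

Third, let $\kappa\to+\infty$. By analytic perturbation theory in $\kappa^{-1}$, the matrix $-\kappa\mathbf N-i\mathbf H$ has a simple eigenvalue
\[
-i\langle\mathbf H\Omega,\Omega\rangle-\frac{s_\lambda}\kappa+O(\kappa^{-2}),\qquad
s_\lambda:=\sum_{J_a>\lambda>J_b}\frac{|W(a,b)|^2}{J_a-J_b}.
\]
Its Riesz projection $\mathbf P$ satisfies $\langle\mathbf P\Omega,\Omega\rangle=1+O(\kappa^{-2})$. The rest of the spectrum contributes an exponentially small amount to $D(i\kappa)$. Hence $\kappa\log|D(i\kappa)|\to-ts_\lambda$.

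The function $\log|D|$ is subharmonic and nonpositive in the upper half-plane. The mean-value inequality gives
\[
\log|D(i\kappa)|\le\frac1\pi\int_\R\frac{\kappa\log|D(\xi)|}{\xi^2+\kappa^2}\,d\xi .
\]
Multiply by $\kappa$ and let $\kappa\to\infty$. By monotone convergence,
\[
\int_\R\|B_\xi\|_{S_2}^2\,d\xi\le-2\int_\R\log|D(\xi)|\,d\xi\le2\pi ts_\lambda .
\]
The two off-diagonal blocks of a unitary matrix have the same $S_2$ norm. Therefore
\[
\sum_{a,b}|J_a-J_b|\,|U_\xi(a,b)|^2=2\int\|B_\xi\|_{S_2}^2\,d\lambda .
\]
Since $\int s_\lambda\,d\lambda\le\frac12\|W\|_{S_2}^2$, integration in $\lambda$ finishes the proof.
\end{proof}

\section{Appendix 2: an example with barriers}

The following construction adapts the barrier method of Simon and Spencer \cite{ss}. It shows that $\sigma$ cannot be negative in Theorem \ref{main}, even when $V=Q$.

\begin{lemma}
For every $K>0$, there is a potential $Q_\omega$, stationary in $y$ and with values in $\{0,K\}$, with the following properties. For $T\ge2$, we have $\int_{-T}^Tq\,dx\le C\log^3T$. Almost surely, $H=p^2+Q_\omega$ has no a.c.\ spectrum in $(-\infty,K)$.
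\end{lemma}
\begin{proof}
Let $\omega_1,\dots,\omega_{d-1}$ be independent $2$-adic integers with Haar distribution, and let $\vartheta_n\omega=\omega+n$. For $j\ge1$, let $G_j$ be the union of the hyperplanes $x=\pm2^j$ and the sets
\[
\{|x|\le2^j,\ y_i+\omega_i\in4^j\Z\},\qquad 1\le i\le d-1,
\]
where $\omega_i$ is taken modulo $4^j$. Let $\mathcal W$ be the union of the $j^2$-neighborhoods of the sets $G_j$, and put $Q=K\one_{\mathcal W}$. The hyperplanes contribute $O(\log^3T)$ to $\int_{-T}^Tq$. The other sets contribute at most $C\sum_j2^jj^24^{-j}<\infty$.

By the Borel--Cantelli lemma, almost surely and for all large $j$, the origin lies in a box $D_j$ with $\partial D_j\subset G_j$ and $\operatorname{dist}(0,\partial D_j)\ge2^j$. Let $\Theta_j$ be the indicator of $D_j$ mollified at unit scale. Then $\Theta_j\to1$ strongly. The gradient of $\Theta_j$ is supported in the unit neighborhood $\mathcal N_j$ of $\partial D_j$, and the volume of $\mathcal N_j$ is at most $C^j$.

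Fix $\Lambda<K$ and let $\chi=\one_{H\le\Lambda}$. Formula \eqref{syl} with $A=p^2+K$ gives
\[
\chi=K\int_0^\infty e^{-s(p^2+K)}\one_{\mathcal W^c}\,e^{sH}\chi\,ds .
\]
The distance from $\mathcal N_j$ to $\mathcal W^c$ is at least $j^2-1$. The Gaussian bounds for the heat kernel and its gradient therefore imply
\[
\|\one_{\mathcal N_j}\chi\|_{S_2}+\|\one_{\mathcal N_j}p\chi\|_{S_2}\le C^je^{-c'j^2}
\]
with some $c'>0$. So the trace norm of
\[
\Phi_j=i\chi[H,\Theta_j]\chi=\chi(p\cdot\nabla\Theta_j+\nabla\Theta_j\cdot p)\chi
\]
tends to zero.

Let $h=\chi h$ be a vector whose spectral measure has a bounded density, and put $h(t)=e^{-itH}h$. Since $\Theta_j\chi$ is compact, $\langle\Theta_jh(t),h(t)\rangle\to0$ as $t\to\infty$. Expand $\Phi_j$ into rank-one operators and apply Plancherel's identity. This gives
\[
\langle\Theta_jh,h\rangle\le\int_0^\infty|\langle\Phi_jh(t),h(t)\rangle|\,dt\le C_h\|\Phi_j\|_{S_1}\to0 .
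\]
Hence $h=0$. Such vectors are dense in the a.c.\ part of the range of $\chi$, and $\Lambda<K$ was arbitrary.
\end{proof}

\end{document}
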